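\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SH}{\mathcal{H}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\pD}[1]{{}^{p}\!D^{\geq #1}}
\newcommand{\ox}{\otimes}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}

\title{The sharp Lefschetz range for determinantal loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

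\begin{document}

\begin{abstract}
We find the optimal range in which the homotopy groups of a
determinantal locus of a morphism $E\to F$ agree with those of the
ambient compact complex manifold, when $E^*\ox F$ is Griffiths
$k$-positive. The locus may be arbitrarily singular, and for homology
the same range holds for ample bundles. We also prove the conjecture
of Fulton and Lazarsfeld on the connectedness of symmetric
determinantal loci, and we locate the first non-zero higher homotopy
group of the Brill-Noether loci of a general curve.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Lefschetz hyperplane theorem compares the topology of a projective
manifold with that of an ample divisor. Its proof by Morse theory
\cite{AF,Bott} adapts to zero sets of sections of Griffiths positive
bundles. For ample bundles there is a homological version, due to
Sommese \cite{So}, and a homotopical one under global generation
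\cite{La,Ok}. This paper deals with determinantal loci. We use the
following notions, which let us treat Griffiths $k$-positive bundles
and ample bundles at the same time.

\begin{definition}\label{def:pos}
Let $V$ be a holomorphic vector bundle of rank $N$ over a compact
connected complex manifold $M$ of dimension $n$, and let
$0\leq k\leq n$. A Finsler metric on $V^*$ is a smooth positive
function $\psi$ on the complement of the zero section, with
$\psi(t\xi)=|t|^2\psi(\xi)$ for $t\in\C^*$. We call $V$ weakly
$k$-positive if $V^*$ has a Finsler metric whose Levi form has at
least $N+k$ positive eigenvalues at every point. We call $V$ convexly
$k$-positive if this metric can be chosen with positive definite real
Hessian along the fibers.
\end{definition}

Recall that $V$ is Griffiths $k$-positive if, for some hermitian
metric, every $T_xM$ contains a $k$-dimensional subspace along whose
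non-zero directions the curvature is positive definite. Such a bundle
is convexly $k$-positive. An ample bundle is weakly $n$-positive, and
convexly so if it is globally generated (Proposition
\ref{prop:examples}).

A pair $(X,Y)$ is {\em $c$-connected\/} if for $0\leq i\leq c$ every
map $(D^i,S^{i-1})\to(X,Y)$ is homotopic, relative to $S^{i-1}$, to a
map into $Y$. Equivalently, $\pi_i(Y)\to\pi_i(X)$ is bijective for
$i<c$ and onto for $i=c$. We call the pair {\em $c$-acyclic\/} if
$H^i(X,Y;\Lambda)=0$ for all $i\leq c$ and all local systems $\Lambda$
of abelian groups on $X$. The same vanishing then holds in homology,
as one sees by using $\Hom(\Lambda,\Q/\Z)$. A $c$-connected pair is
$c$-acyclic.

Let $\phi:E\to F$ be a morphism of holomorphic vector bundles over $M$,
of ranks $e\leq f$, and let $0\leq r<e$. Write
$$
 D_r=\{x\in M:\rank\phi_x\leq r\},\qquad G=\Gr(e-r,E),
$$
and let $Z\subset G$ be the set of subspaces on which $\phi$ vanishes.
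It maps onto $D_r$, with grassmannians as fibers. For statements about
$D_r$ the condition $e\leq f$ is no restriction, since $\phi$ can be
transposed. Put
$$
 \delta_j=k-(e-r+j)(f-r+j),\qquad 0\leq j\leq r .
$$
Our first result concerns $Z$.

\begin{theorem}\label{thm:grass}
If $E^*\ox F$ is weakly $k$-positive, then $(G,Z)$ is
$\delta_0$-acyclic. If it is convexly $k$-positive, then $(G,Z)$ is
$\delta_0$-connected.
\end{theorem}

For ample bundles and constant coefficients the first statement is due
to Fulton and Lazarsfeld \cite{FL}. For Griffiths $k$-positive bundles
and smooth $Z$, the second is the main theorem of Mu\~noz and Presas
\cite[Theorem 1.5]{MP}. Since we need no smoothness, we can apply
Theorem \ref{thm:grass} to all ranks at once and pass from $Z$ to the
determinantal locus itself. Define
$$
 \nu_j=\max\{\delta_j,-1\}+j(j+2),\qquad
 \nu=\min_{0\leq j\leq r}\nu_j .
$$
The main result is the following.

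\begin{theorem}\label{thm:main}
Let $\phi:E\to F$ be any morphism as above.
\begin{enumerate}
\item[(a)] If $E^*\ox F$ is convexly $k$-positive, for instance
Griffiths $k$-positive, then $(M,D_r)$ is $\nu$-connected.
\item[(b)] If $E^*\ox F$ is weakly $k$-positive, for instance ample
with $k=n$, then $(M,D_r)$ is $\nu$-acyclic and
$\min\{\nu,1\}$-connected. For $\nu\geq2$ the kernel of
$\pi_1(D_r)\to\pi_1(M)$ is a perfect group, and the pair is
$\nu$-connected if and only if this group is trivial.
\item[(c)] The number $\nu$ is optimal for all values of $n,k,e,f,r$.
There are examples, with $M$ projective and $E^*\ox F$ Griffiths
$k$-positive, in which $(M,D_r)$ is not $(\nu+1)$-acyclic.
\end{enumerate}
\end{theorem}

The sequence $\delta_j+j(j+2)=\delta_0-j(e+f-2r-2)$ is non-increasing.
So if $\delta_0\geq0$ and $l$ is the largest index with
$\delta_l\geq0$, then
\begin{equation}\label{eq:nu}
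 \nu=\min\{\nu_l,\nu_{l+1}\}=\min\{\delta_l+l(l+2),\ (l+2)^2-2\},
\end{equation}
where the second term is omitted if $l=r$. The best earlier range that
we know is that of Debarre \cite[Theorem 2.2]{De}, for ample bundles.
For $l\geq1$ it gives isomorphisms in cohomology up to degree $2l$, or
$2l+1$ if $\delta_l\geq1$. By \eqref{eq:nu} they persist at least up
to degree $l^2+2l-1$.

We have not been able to decide whether the perfect group in (b) is
always trivial for ample bundles, even when $r=0$. Note that ample
bundles need not be Griffiths positive \cite{DX}; see also \cite{LW}
for Finsler metrics.

Next we replace the matrices of rank at most $r$ by an arbitrary cone,
that is, a closed $\C^*$-invariant subvariety of a vector bundle $V$.
Following \cite{So}, $V$ is {\em $q$-ample\/} if, on the bundle of
lines in $V^*$, some positive power of $\SO(1)$ is globally generated
and defines a map with fibers of dimension at most $q$. Thus $0$-ample
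means ample.

\begin{theorem}\label{thm:cone}
Let $V$ be a $q$-ample bundle of rank $N$ over a complex projective
variety, let $\phi$ be a section of $V$, and let $Y\subset V$ be an
irreducible cone. Then $\phi^{-1}(Y)$ is non-empty if
$\dim Y\geq N+q$, and connected if $\dim Y>N+q$.
\end{theorem}

Consider the three classical kinds of determinantal locus $D$ of a
section $\phi$ of $V$. Here $L$ is a line bundle and $\kappa_0$ is the
expected codimension of $D$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
 V & D & \kappa_j & \lambda_j\\ \hline
 E^*\ox F & \rank\phi\leq r<e & (e-r+j)(f-r+j) & j(j+2)\\
 S^2E^*\ox L & \rank\phi\leq r<e & \binom{e-r+j+1}{2} & j(j+3)/2\\
 \bigwedge^2E^*\ox L & \rank\phi\leq 2r\leq e-2 &
   \binom{e-2r+2j}{2} & j(2j+3)
\end{array}
$$

\begin{theorem}\label{thm:sym}
Let $M$ be an irreducible complex projective variety of dimension $n$,
and let $V$ be as in the table and $(n-k)$-ample. If $k>\kappa_0$, then
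$D$ is non-empty and connected. If $M$ is a local complete
intersection, then $H_i(M,D;\Z)=0$ for
$$
 i\leq\min_{0\leq j\leq r}\bigl(\max\{k-\kappa_j,-1\}+\lambda_j\bigr).
$$
\end{theorem}

In the symmetric case with $V$ ample, the connectedness was conjectured
by Fulton and Lazarsfeld (see \cite[Conjecture 1]{Ch}). Tu \cite{Tu}
proved it for even $r$, as well as its skew-symmetric analogue. For odd
$r$, Harris and Tu \cite{HT} proved it when $n-\kappa_0\geq e-r$, and
Chaput \cite{Ch} when $M$ is smooth, $e-r\leq4$ and
$\dim D=n-\kappa_0\geq2$. To our knowledge the general case of odd rank
was open. A Lefschetz theorem for skew-symmetric loci is in \cite{De}.

Finally, let $C$ be a smooth projective curve of genus $g\geq2$, and
let $s\geq0$ and $d$ satisfy $g-d+s\geq1$. Denote by
$W^s_d(C)\subset\Jac^d(C)$ the locus of line bundles with $h^0>s$, and
by $G^s_d(C)$ the variety of linear series of degree $d$ and dimension
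$s$. Put $\rho_j=g-(s+1+j)(g-d+s+j)$, so that $\rho_0$ is the
Brill-Noether number.

\begin{theorem}\label{thm:BN}
Suppose that $\rho_0\geq2$, and let
$$
 \nu=\min_{j\geq0}\bigl(\max\{\rho_j,-1\}+j(j+2)\bigr).
$$
For every curve $C$ we have
$$
 \pi_1(W^s_d(C))=\Z^{2g},\qquad
 \pi_i(W^s_d(C))=0\quad\text{for } 2\leq i<\nu .
$$
If $C$ is general, then $\pi_\nu(W^s_d(C))\neq0$. If $d\leq g-1$, then
for every $C$ we also have $\pi_1(G^s_d(C))=\Z^{2g}$ and
$\pi_i(G^s_d(C))=\pi_i(BU(s+1))$ for $2\leq i<\rho_0$.
\end{theorem}

For general curves, the statements on $\pi_1$ and on $G^s_d(C)$ are in
\cite[Theorem 1.6]{MP}, and \cite[Corollary 1.7]{MP} gives the vanishing
for $2\leq i\leq2l$ when $\rho_l\geq0$. For $W^1_{99}$ on a general
curve of genus $100$ that range is $2\leq i\leq16$, whereas the first
non-zero higher homotopy group is $\pi_{80}$. The intersection
cohomology of $W^s_d(C)$ for general $C$ is computed in \cite{FF}.

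\section{Proof of Theorem \ref{thm:grass}}\label{sec:grass}

We begin by checking the examples given after Definition
\ref{def:pos}.

\begin{proposition}\label{prop:examples}
\begin{enumerate}
\item[(a)] A Griffiths $k$-positive bundle is convexly $k$-positive.
\item[(b)] An ample bundle is weakly $n$-positive.
\item[(c)] Let $V$ be weakly $k$-positive. If $V^*$ is a holomorphic
subbundle of a flat hermitian bundle, for instance if $V$ is globally
generated, then $V$ is convexly $k$-positive.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $\psi=|\xi|^2$ for the dual metric. In a suitable holomorphic
frame centered at $x$ we have
$\psi=\sum H_{\alpha\beta}(z)\xi_\alpha\bar\xi_\beta$ with
$H=I+O(|z|^2)$. The Levi form at $(x,\xi)$, on a vector $(v,\eta)$, is
$$
 |\eta|^2+\sum(\partial_v\bar\partial_vH_{\alpha\beta})\,
 \xi_\alpha\bar\xi_\beta .
$$
The second term is minus the curvature of $V^*$. So it is positive for
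all non-zero $v$ in a subspace of dimension $k$.

(b) A metric of positive curvature on $\SO(1)$, over the bundle $P$ of
lines in $V^*$, gives a Finsler metric $\psi$ such that the Levi form
of $\log\psi$ is pulled back from a positive form on $P$. The Levi form
of $\psi$ is obtained by adding $|\partial\log\psi|^2$ and multiplying
by $\psi$. Hence it is positive definite.

(c) The square $|\xi|^2$ of the flat norm is plurisubharmonic on $V^*$.
If $\psi$ is as in Definition \ref{def:pos} and $\epsilon>0$, the Levi
form of $|\xi|^2+\epsilon\psi$ has at least $N+k$ positive eigenvalues.
By homogeneity and compactness, its Hessian along the fibers is
positive definite for small $\epsilon$.
\end{proof}

Now let $V=E^*\ox F$ be weakly $k$-positive and put $a=e-r$. We
identify $V^*$ with $\Hom(F,E)$ by means of the trace. Following Fulton
and Lazarsfeld \cite{FL}, consider
$$
 B=\{\xi\in V^*:\Tr(\xi\phi)=1\},\qquad
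 A=\{(U,\xi)\in G\times_MB:\im\xi\subset U\}.
$$
The set $B$ is a closed submanifold of $V^*$ which misses the zero
section, and it projects isomorphically onto an open subset of $P$. The
projection $\mu:A\to B$ is proper. The fiber of $A\to G$ over $U$ is
empty if $U\in Z$, and otherwise it is an affine hyperplane in
$\Hom(F_x,U)$. So $A$ is an affine bundle over $G-Z$, of complex
dimension $n+ar+af-1$. Since $\dim G=n+ar$, we have
\begin{equation}\label{eq:dim}
 \dim A+n-k=2\dim G-\delta_0-1 .
\end{equation}

In general $\mu$ is not an immersion, so positivity is lost when we
pull back by it. We avoid this loss by perturbing the metric. The idea
of perturbing comes from \cite[Proposition 3.2]{MP}. We perturb among
Finsler metrics and do not rely on that proposition, whose proof (in the
arXiv version) uses at the submersivity step the injectivity that it
aims to establish.

\begin{proposition}\label{prop:morse}
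The metric $\psi$ in Definition \ref{def:pos} can be chosen so that
$h=\psi\circ\mu$ is a Morse function on $A$, with compact sublevel sets
and with all indices at most $2\dim G-\delta_0-1$. In the convex case
this can be done keeping the convexity of $\psi$.
\end{proposition}

\begin{proof}
The sublevel sets are compact because $M$ is compact, $B$ is closed in
$V^*$ and $\mu$ is proper.

Regard $A$ as an open subset of the bundle over $G$ whose fiber at $U$
is the space of lines in $\Hom(F_x,U)$. For $0\leq u<a$, the locus
$A_u$ where $\rank\xi=a-u$ is then a submanifold of codimension
$u(f-a+u)$. At a point $(U,\xi)\in A_u$ we have
$$
 \ker d\mu=\{\alpha\in\Hom(U,E_x/U):\alpha\circ\xi=0\},
$$
which has dimension $ur$.

Choose a smooth embedding $\chi:P\to\R^m$ and put
$\psi_t=\psi\, e^{\langle t,\chi\rangle}$ for $t\in\R^m$. As $P$ is
compact, the conditions on the Levi form and on convexity persist for
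small $t$. Let
$$
 g_t=\log\psi_t\circ\mu=g_0+\langle t,\chi\circ\mu\rangle .
$$
For $y\in A_u$, the linear map
$t\mapsto d_y\langle t,\chi\circ\mu\rangle$ is onto the annihilator of
$\ker d_y\mu$. This space has real dimension $2(\dim A-ur)$ and contains
$d_yg_0$. Therefore
$$
 \{(y,t)\in A_u\times\R^m: y\text{ is a critical point of }g_t
 \text{ on }A\}
$$
is an affine bundle over $A_u$, of real dimension $m-2u(f-a+u-r)$.
Since $f\geq e=a+r$, this is less than $m$ when $u\geq1$. Hence for
almost every $t$ all critical points of $g_t$ lie in $A_0$. Over $A_0$
the map $(y,t)\mapsto d_yg_t$ is transverse to the zero section, so by
Sard's theorem they are non-degenerate for almost every $t$. We replace
$\psi$ by $\psi_t$ for a small $t$ with both properties.

Let $y\in A_0$ be a critical point of $h$, and let $T\subset T_yA$ be a
real subspace on which the Hessian $H_h$ is negative definite. The Levi
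form of $h$ is $\frac14(H_h(v)+H_h(iv))$, so it is negative definite on
the complex subspace $T\cap iT$. Since $\mu$ is a holomorphic immersion
at $y$, the hypothesis on $\psi$ gives $\dim_\C(T\cap iT)\leq n-k$. Thus
$2\dim_\R T-2\dim A\leq2(n-k)$, and we conclude by \eqref{eq:dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grass}]
By Proposition \ref{prop:morse}, $A$ has the homotopy type of a
CW-complex of dimension at most $2\dim G-\delta_0-1$, and hence so does
$G-Z$. Poincar\'e duality gives, for $i\leq\delta_0$,
$$
 H^i(G,Z;\Lambda)=H^i_c(G-Z;\Lambda)\cong
 H_{2\dim G-i}(G-Z;\Lambda)=0 .
$$

Suppose now that $\psi$ is convex. Each fiber of $A\to G-Z$ is an affine
subspace of some $V^*_x$ not containing the origin. On it, $h$ is proper
and has positive definite Hessian. So it has a single critical point
there, a non-degenerate minimum, which varies smoothly with the fiber.
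The minimum value is a smooth function $h_0$ on $G-Z$. Its sublevel sets
are the images of those of $h$, so they are compact. The critical points
of $h$ and $h_0$ correspond bijectively, and the Hessian of $h$ is the
direct sum of that of $h_0$ and a positive definite form. Hence $-h_0$
is a Morse function with all indices at least $\delta_0+1$.

For a regular value $c$ of $h_0$, put $\Omega_c=Z\cup\{h_0\geq c\}$.
Up to homotopy, $G$ is obtained from $\Omega_c$ by attaching cells of
dimension at least $\delta_0+1$, so $(G,\Omega_c)$ is
$\delta_0$-connected. The analytic set $Z$ is a subcomplex of a
triangulation of $G$, so it is a strong deformation retract of an open
neighborhood $\Omega$. Since $h_0$ is bounded on $G-\Omega$, we have
$\Omega_c\subset\Omega$ for large $c$. A map $(D^i,S^{i-1})\to(G,Z)$
with $i\leq\delta_0$ can now be pushed, relative to $S^{i-1}$, first
into $\Omega_c$ and then into $Z$.
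\end{proof}

\section{Determinantal loci}\label{sec:det}

To prove Theorem \ref{thm:main} we replace $(M,D_r)$ by a pair
assembled from the grassmannian bundles of all ranks. This is a form of
the conical resolutions of Vassiliev \cite{Va}. Cohomology in this
section is sheaf cohomology. Let $K(j,m)$ be the space of positive
semidefinite hermitian $m\times m$ matrices of rank at most $j$. The
term $j(j+2)$ in $\nu_j$ comes from the following computation.

\begin{proposition}\label{prop:K}
Let $m>j\geq0$ and let $\Lambda$ be an abelian group. Then
$H^i_c(K(j,m);\Lambda)$ is zero for $i<j(j+2)$, and is naturally
isomorphic to $\Lambda$ for $i=j(j+2)$.
\end{proposition}

\begin{proof}
The space $K(0,m)$ is a point. Taking the trace-free part of a matrix
gives a homeomorphism $K(j,j+1)\cong\R^{j(j+2)}$. So let $j\geq1$ and
$m\geq j+2$, and use induction on $m$.

The closed subset $\{g_{mm}=0\}$ of $K(j,m)$ is $K(j,m-1)$. A matrix $g$
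with $g_{mm}>0$ is written uniquely as $ww^*+g'$, with
$w\in\C^{m-1}\times\R_{>0}$ and $g'\in K(j-1,m-1)$. So the complement of
$K(j,m-1)$ is homeomorphic to $\R^{2m-1}\times K(j-1,m-1)$. Its
compactly supported cohomology vanishes in degrees below
$$
 2m-1+j^2-1\geq j(j+2)+2 .
$$
Hence restriction to $K(j,m-1)$ is an isomorphism on $H^i_c$ for
$i\leq j(j+2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (a) and (b)]
Fix a hermitian metric on $E$ and put $a=e-r$. Let $X$ be the compact
space of pairs $(x,b)$, where $b$ is a hermitian endomorphism of $E_x$
with
$$
 0\leq b\leq1,\qquad \dim\ker(1-b)\geq a .
$$
Let $X'\subset X$ be the closed subset where $\phi_x\circ b=0$. The
fibers of $X\to M$ are star-shaped about the identity. The image of $X'$
is $D_r$, and its fiber over $x\in D_r$ is star-shaped about the
orthogonal projection onto $\ker\phi_x$. By the Vietoris-Begle theorem,
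for every local system $\Lambda$ on $M$,
\begin{equation}\label{eq:VB}
 H^i(M,D_r;\Lambda)\cong H^i(X,X';\Lambda)=H^i_c(X-X';\Lambda).
\end{equation}

For $0\leq j\leq r$ let $\Sigma_j\subset X-X'$ be the set where
$\rank b=a+j$. These sets partition $X-X'$, and each union
$\Sigma_{\geq j}=\bigcup_{i\geq j}\Sigma_i$ is open. Put
$G_j=\Gr(a+j,E)$, and let $Z_j\subset G_j$ be the set of subspaces on
which $\phi$ vanishes. The map $b\mapsto\im b$ makes $\Sigma_j$ a fiber
bundle over $G_j-Z_j$ with structure group $U(a+j)$. Its fiber over $U$
is identified with $K(j,a+j)$ by $b\mapsto(b|_U)^{-1}-1$. The structure
group is connected, so the Leray spectral sequence with compact supports
reads
$$
 E_2^{pq}=H^p(G_j,Z_j;\Lambda^q)\ \Longrightarrow\
 H^{p+q}_c(\Sigma_j;\Lambda),
$$
where $\Lambda^q$ is pulled back from the local system
$x\mapsto H^q_c(K(j,a+j);\Lambda_x)$ on $M$. By Theorem
\ref{thm:grass}, with $r-j$ in place of $r$, we have $E_2^{pq}=0$ for
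$p\leq\max\{\delta_j,-1\}$. By Proposition \ref{prop:K}, $E_2^{pq}=0$
for $q<j(j+2)$. Therefore
\begin{align}
 H^i_c(\Sigma_j;\Lambda)&=0\qquad\text{for } i\leq\nu_j,
   \label{eq:van}\\
 H^{\nu_j+1}_c(\Sigma_j;\Lambda)&\cong
   H^{\max\{\delta_j,-1\}+1}(G_j,Z_j;\Lambda). \label{eq:first}
\end{align}
It follows from \eqref{eq:VB} and \eqref{eq:van} that $(M,D_r)$ is
$\nu$-acyclic.

Let $\tilde M$ be the universal cover of $M$, and $\tilde D$ the
preimage of $D_r$ in it. Taking $\Lambda=\Z[\pi_1(M)]$ we get
$H_i(\tilde M,\tilde D;\Z)=0$ for $i\leq\nu$. If $\nu\geq0$, then $D_r$
is non-empty. If $\nu\geq1$, then $\tilde D$ is connected. So $D_r$ is
connected and $\pi_1(D_r)\to\pi_1(M)$ is onto, with kernel
$\pi_1(\tilde D)$. If $\nu\geq2$, then $H_1(\tilde D;\Z)=0$, so the
kernel is perfect. When it is trivial, the relative Hurewicz theorem
shows that $(\tilde M,\tilde D)$, and hence $(M,D_r)$, is
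$\nu$-connected. The converse is clear. This proves (b).

For (a) it remains to see that the kernel is trivial when $\nu\geq2$.
In that case $\delta_0\geq2$, so Theorem \ref{thm:grass} gives
$\pi_1(Z)\cong\pi_1(G)\cong\pi_1(M)$. The surjection $Z\to D_r$ is
proper with connected fibers. Hence it pulls back connected coverings
to connected coverings, and $\pi_1(Z)\to\pi_1(D_r)$ is onto. Since the
composite $\pi_1(Z)\to\pi_1(D_r)\to\pi_1(M)$ is bijective, both maps
are bijective.
\end{proof}

The bound is attained by every sufficiently transverse morphism over an
abelian variety, as we now show.

\begin{proposition}\label{prop:sharp}
Let $M$ be an abelian variety, $E^*\ox F$ ample and $k=n$. Assume that
$\delta_0\geq0$, and let $l\leq r$ be the largest index with
$\delta_l\geq0$. Suppose that $D_{r-l-1}$ is empty and that the scheme
$D_{r-l}$ is smooth of dimension $\delta_l$. Then $(M,D_r)$ is not
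$(\nu+1)$-acyclic.
\end{proposition}

\begin{proof}
By \eqref{eq:van}, $H^\nu_c(\Sigma_i;\Lambda)=0$ for all $i$. So
$H^{\nu+1}_c(\Sigma_{\geq j};\Lambda)$ injects into
$H^{\nu+1}(M,D_r;\Lambda)$ for every $j$. It is therefore enough to find
$j$ and $\Lambda$ with
\begin{equation}\label{eq:goal}
 H^{\nu+1}_c(\Sigma_j;\Lambda)\neq0,\qquad
 H^{\nu+2}_c(\Sigma_i;\Lambda)=0\quad\text{for all } i>j .
\end{equation}
By \eqref{eq:nu} there are two cases.

Suppose that $l<r$ and $\nu=\nu_{l+1}$. Take $j=l+1$ and $\Lambda=\C$.
As $Z_j$ is empty, \eqref{eq:first} gives
$H^{\nu+1}_c(\Sigma_j;\C)=H^0(G_j;\C)\neq0$. For $i>j$ we have
$\nu_i=i(i+2)-1\geq\nu+2$, so \eqref{eq:goal} follows from
\eqref{eq:van}.

Suppose that $\nu=\nu_l$. Take $j=l$, and let $\Lambda$ be a non-trivial
complex local system of rank one. As $M$ is a torus,
$H^*(M;\Lambda)=0$. Hence $H^*(G_i;\Lambda)=0$ for all $i$. For $i>l$
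the set $Z_i$ is empty, so the spectral sequence gives
$H^*_c(\Sigma_i;\Lambda)=0$. Moreover, by \eqref{eq:first},
$$
 H^{\nu+1}_c(\Sigma_l;\Lambda)\cong H^{\delta_l+1}(G_l,Z_l;\Lambda)
 \cong H^{\delta_l}(Z_l;\Lambda).
$$
Here $Z_l\cong D_{r-l}$ is a manifold of dimension $\delta_l$. By
Theorem \ref{thm:grass} it is non-empty, and its cohomology with
coefficients in $\Lambda$ or $\Lambda^{-1}$ vanishes below degree
$\delta_l$. By Poincar\'e duality the cohomology is concentrated in
degree $\delta_l$, so
$$
 \dim H^{\delta_l}(Z_l;\Lambda)=(-1)^{\delta_l}\chi(D_{r-l})
 =\int_{D_{r-l}}c(T^*D_{r-l})=\int_{D_{r-l}}c(\SN^*)^{-1},
$$
where $\SN$ is the normal bundle of $D_{r-l}$ in $M$. The last integral
is the top self-intersection of $\SO(1)$ on the bundle of lines in
$\SN^*$. But $\SN=\Hom(\ker\phi,\coker\phi)$ is a quotient of the
restriction of $E^*\ox F$, so it is ample and the integral is positive.
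This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (c)]
Let $M_0$ be an abelian variety of dimension $k$, with a very ample line
bundle $L$. Take $E=\SO^{\oplus e}$, $F=L^{\oplus f}$ and $\phi$
general. Then $E^*\ox F$ is Griffiths positive and globally generated,
so $\phi$ is transverse to the stratification by rank. If $\delta_0<0$,
then $\nu=-1$ and $D_r$ is empty. Otherwise Proposition \ref{prop:sharp}
applies. In both cases $(M_0,D_r)$ is not $(\nu+1)$-acyclic.

Now pull back to $M=M_0\times\mathbb{P}^{n-k}$. The bundle becomes
Griffiths $k$-positive. The new pair retracts onto $(M_0,D_r)$, so it is
not $(\nu+1)$-acyclic either.
\end{proof}

\section{Cones and symmetric determinantal loci}\label{sec:cone}

For a general cone there is no grassmannian construction to work with,
and we use constructible complexes instead. In this section $M$ is a
complex projective variety. Complexes are bounded and algebraically
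constructible, with coefficients in a field $\FF$, and $\pD{c}$ refers to
the middle perverse $t$-structure. We need the following standard facts
\cite[\S4.1, \S4.2]{BBD}, where $g$ is a morphism of varieties.
\begin{enumerate}
\item[(i)] If $g$ is smooth of relative dimension $d$, then $g^*$ maps
$\pD{c}$ to $\pD{c+d}$.
\item[(ii)] If $g$ is affine, then $Rg_!$ preserves $\pD{c}$ (Artin
vanishing).
\item[(iii)] If the fibers of $g$ have dimension at most $q$, then
$Rg_*$ maps $\pD{c}$ to $\pD{c-q}$.
\item[(iv)] On a variety that is locally the zero set of $m$ functions
on a smooth variety of dimension $d$, every local system lies in
$\pD{d-m}$.
\end{enumerate}
The last one follows from (ii), applied to complements of principal
divisors.

Call a complex $K$ on a vector bundle $V$ {\em conic\/} if its
pull-backs to $\C^*\times V$ by the action and by the projection are
isomorphic. Its cohomology sheaves are then constant on the
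$\C^*$-orbits. The next proof uses the kernel of the Fourier-Sato
transform \cite[\S3.7]{KS}.

\begin{proposition}\label{prop:conic}
Let $V$ be a $q$-ample bundle of rank $N\geq1$ over $M$, let $\phi$ be a
section, and let $K\in\pD{c}(V)$ be conic. Then $H^i(V,\phi(M);K)=0$ for
$i\leq c-N-q$.
\end{proposition}

\begin{proof}
After a shift we may assume that $c=q-N+1$. We then have to prove the
vanishing for $i<2-2N$.

Let $M^\circ$ be the open set where $\phi\neq0$. For $I\subset\C$ put
$$
 R_I=\{z\phi(x):x\in M^\circ,\ z\in I\}\cong M^\circ\times I,
$$
and let $\Pi=\{\operatorname{Re}z\geq0\}$. A half-open interval has no
compactly supported cohomology with constant coefficients. Projecting to
$M^\circ$, we see that $H^*_c(R_I;K)=0$ when $I$ is $(0,1]$,
$[1,\infty)$ or $\Pi-[0,\infty)$. The last of these sets is the product
of a ray and two half-open arcs.

Consider the compact set $J=\{z\phi(x):x\in M,\ 0\leq z\leq1\}$.
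Restriction to the zero section is an isomorphism on $H^*(V;K)$ because
$K$ is conic \cite[Proposition 3.7.5]{KS}. It is an isomorphism on
$H^*(J;K)$ because the complement of the zero section in $J$ is
$R_{(0,1]}$. Hence
\begin{equation}\label{eq:halfplane}
\begin{split}
 H^i(V,\phi(M);K)&\cong H^i(J,\phi(M);K)=H^i_c(R_{[0,1)};K)\\
 &\cong H^i_c(R_{[0,\infty)};K)\cong H^i_c(R_\Pi;K).
\end{split}
\end{equation}

Let $B=\{\xi\in V^*:\xi(\phi)=1\}$. It is isomorphic to the open subset
of the bundle of lines in $V^*$ where $\phi$, seen as a section of
$\SO(1)$, does not vanish. By $q$-ampleness there is a proper map from
$B$ to an affine variety $B'$, with fibers of dimension at most $q$. Put
$W=V\times_MB$. The projection $p:W\to V$ is smooth of relative
dimension $N-1$. The function $t(v,\xi)=\xi(v)$ on $W$ factors as
$$
 W\longrightarrow B\times\C\longrightarrow B'\times\C
 \longrightarrow\C .
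$$
The outer maps are affine, and the middle one is proper with fibers of
dimension at most $q$. By (i), (ii) and (iii), the complex $Q=Rt_!p^*K$
lies in $\pD{0}(\C)$.

Thus $\SH^i(Q)=0$ for $i<-1$, and $\SH^{-1}(Q)$ has no non-zero section
supported at a point. This sheaf is locally constant off a finite set
$S$. A compactly supported section of its restriction to $\Pi$ vanishes
on the connected unbounded set $\Pi-S$. Its germ at a point of
$S\cap\Pi$ then vanishes on part of a punctured disc, hence on all of
it, and so is zero. Therefore $H^i_c(\Pi;Q)=0$ for $i<0$. By base
change,
\begin{equation}\label{eq:artin}
 H^i_c(t^{-1}(\Pi);p^*K)=0\qquad\text{for } i<0 .
\end{equation}

Finally we look at the fiber of $p:t^{-1}(\Pi)\to V$ over $v\in V_x$. It
is empty unless $x\in M^\circ$. If $x\in M^\circ$ and
$v\notin\C\phi(x)$, then $t$ is a non-constant affine function on
$B_x\cong\C^{N-1}$. So the fiber is a closed half-space, which has no
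compactly supported cohomology. If $v=z\phi(x)$, the fiber is $B_x$ when
$z\in\Pi$, and is empty otherwise. So only the closed subset
$p^{-1}(R_\Pi)$ contributes to the cohomology. It is a complex affine
bundle of rank $N-1$ over $R_\Pi$, whence
$$
 H^i_c(t^{-1}(\Pi);p^*K)\cong H^{i+2-2N}_c(R_\Pi;K).
$$
The result follows from \eqref{eq:halfplane} and \eqref{eq:artin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $\iota$ be the inclusion in $V$ of the smooth locus of $Y$, which is
connected. The complex $K=R\iota_*\Q$ is conic by smooth base change, and
it lies in $\pD{\dim Y}$ by (iii) and (iv). By Proposition
\ref{prop:conic}, the map
$$
 \Q=H^0(V;K)\longrightarrow H^0(\phi(M);K)
 =H^0(Y\cap\phi(M);\iota_*\Q)
$$
is injective if $\dim Y\geq N+q$, and bijective if $\dim Y>N+q$. In the
first case $Y\cap\phi(M)$ is non-empty. In the second it is connected,
because the constant sheaf on $Y$ is a subsheaf of $\iota_*\Q$.
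\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The rank condition defines an irreducible cone $Y\subset V$ of dimension
$n+N-\kappa_0$, with $D=\phi^{-1}(Y)$. So the first statement is a case
of Theorem \ref{thm:cone}.

Let $M$ be a local complete intersection. Let $\iota_j:S_j\to V$ be the
stratum of $Y$ where the rank is $r-j$, or $2r-2j$ in the skew-symmetric
case. It is smooth over $M$, so it is a local complete intersection of
dimension $n+N-\kappa_j$. Taking Schur complements, we see that near a
point of $S_j$ the cone $Y$ is the product of $S_j$ with the cone
$Y_j\subset\C^{\kappa_j}$ of matrices of the same kind and of rank at
most $j$, respectively $2j$.

We use the following results of Bruns and Schw\"anzl \cite{BS} and of
Barile \cite{Ba}. Over $\C$, the $m\times m'$ matrices of rank less than
$u$ are cut out set-theoretically by $mm'-u^2+1$ equations. The
symmetric $m\times m$ matrices of rank less than $u$ are cut out by
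$\binom{m+1}2-\binom{u+1}2+1$ equations, and the skew-symmetric ones of
rank less than $2u$ by $\binom m2-\binom{2u}2+1$ equations. For $u=j+1$
these say that $Y_j$ is cut out by $\kappa_j-\lambda_j$ equations. By
(iv), $H^i_{\{0\}}(Y_j;\FF)=0$ for $i<\lambda_j$.

It follows that the cohomology sheaves of $\iota_j^!\FF_Y$ are locally
constant and vanish in degrees below $\lambda_j$. So the conic complex
$K_j=R\iota_{j*}\iota_j^!\FF_Y$ has no cohomology sheaves in degrees
below $\lambda_j$, and by (iii) and (iv) it lies in
$\pD{n+N-\kappa_j+\lambda_j}$. The first property shows that
$H^i(V,\phi(M);K_j)$ vanishes for $i\leq\lambda_j-1$. The second, by
Proposition \ref{prop:conic}, shows that it vanishes for
$i\leq k-\kappa_j+\lambda_j$.

The sheaf $\FF_Y$ is an iterated extension of $K_0,\ldots,K_r$. The
projection $Y\to M$ is a homotopy equivalence which maps $Y\cap\phi(M)$
homeomorphically onto $D$. Hence
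$$
 H^i(M,D;\FF)\cong H^i(V,\phi(M);\FF_Y)=0
$$
in the stated range. Since this holds for every field $\FF$, the
integral homology vanishes in the same range.
\end{proof}

\section{Application to Brill-Noether theory}\label{sec:BN}

We use the determinantal description of $W^s_d(C)$ in
\cite[Chapter IV, \S3]{ACGH}. Let $\SL$ be a Poincar\'e bundle on
$\Jac^d(C)\times C$, and let $\SL_x$ be its restriction to
$\Jac^d(C)\times\{x\}$. Normalize $\SL$ so that one $\SL_x$ is trivial.
Then every $\SL_x$ is algebraically equivalent to zero, so it carries a
flat hermitian metric. Take a reduced divisor $\Gamma=x_1+\cdots+x_m$
with $m$ large. Writing $p$ for the projection to $\Jac^d(C)$, put
$$
 E=p_*\SL(\Gamma),\qquad
 F=p_*(\SL(\Gamma)/\SL)\cong\bigoplus_{i=1}^m\SL_{x_i}.
$$
These bundles have ranks $e=d+m+1-g$ and $f=m$. For the natural map
$\phi:E\to F$ and $r=e-s-1$ we have $D_r=W^s_d(C)$ and $Z=G^s_d(C)$.
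With $k=g$ we have $\delta_j=\rho_j$.

The positivity we need also follows from the curvature computation in
\cite[\S4]{MP}. Here is a direct argument.

\begin{proposition}\label{prop:picard}
For every smooth curve $C$, the bundle $E^*\ox F$ is ample and convexly
$g$-positive.
\end{proposition}

\begin{proof}
Ampleness is proved in \cite[\S2]{FL}; see also
\cite[Chapter VII, \S2]{ACGH}. Evaluation at $d+m+1$ distinct points
$y_i$ of $C$ is injective on every fiber of $E$. So $E$ is a subbundle
of $\bigoplus\SL_{y_i}$, and $E\ox F^*$ is a subbundle of a flat
hermitian bundle. Now apply Proposition \ref{prop:examples} (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BN}]
Write $M=\Jac^d(C)$ and $W=W^s_d(C)$. For large $m$ the number $\nu$ in
the statement is the one in Theorem \ref{thm:main}, and $\nu\geq2$
because $\rho_0\geq2$. By Proposition \ref{prop:picard} and Theorem
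\ref{thm:main} (a), applied to $\phi$ or to its transpose, the pair
$(M,W)$ is $\nu$-connected. Hence $\pi_1(W)=\Z^{2g}$. As $M$ is
aspherical, $\pi_i(W)\cong\pi_{i+1}(M,W)$ for $i\geq2$, and this group
vanishes for $i<\nu$.

Let $C$ be general, and let $l$ be the largest index with
$\rho_l\geq0$. By the Brill-Noether and Gieseker-Petri theorems
\cite[Chapter V, \S1]{ACGH}, $W^{s+l+1}_d(C)$ is empty and the scheme
$W^{s+l}_d(C)$ is smooth of dimension $\rho_l$. By Proposition
\ref{prop:sharp}, $(M,W)$ is not $(\nu+1)$-connected. So
$\pi_\nu(W)\cong\pi_{\nu+1}(M,W)\neq0$.

Finally, if $d\leq g-1$ then $e\leq f$, and Theorem \ref{thm:grass}
shows that $(G,G^s_d(C))$ is $\rho_0$-connected for every $C$. The space
$G$ fibers over the torus $M$ with fiber $\Gr(s+1,e)$. So
$\pi_1(G)=\Z^{2g}$ and $\pi_i(G)=\pi_i(\Gr(s+1,e))$ for $i\geq2$. For
$m$ large the latter group is $\pi_i(BU(s+1))$ throughout the range
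$i<\rho_0$.
\end{proof}

\end{document}
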